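\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\epsilon}

\title[K but not Bernoulli in dimension three]{A Kolmogorov diffeomorphism in dimension three which is not Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, for some $\alpha>0$, a volume preserving $C^{1+\alpha}$ diffeomorphism of a closed three dimensional manifold which has the $K$ property and is not Bernoulli. By Pesin's theorem there is no such map in dimension two. The obstruction to the Bernoulli property is a sequence of large unions of cylinders whose Hamming neighbourhoods do not fill the space.
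\end{abstract}

\maketitle

\section{Introduction}

Every Bernoulli system has the Kolmogorov, or $K$, property, and Ornstein~\cite{Or} showed that the converse fails. For smooth systems the two properties are harder to separate. Pesin~\cite{Pe} proved that they coincide for volume preserving $C^{1+\alpha}$ diffeomorphisms without zero Lyapunov exponents, and therefore on surfaces. The first smooth $K$ system which is not Bernoulli was found by Katok~\cite{K80} in dimension eight. Rudolph~\cite{Ru}, building on Kalikow~\cite{Kal}, gave examples in dimension five, and Kanigowski, Rodriguez Hertz and Vinhage~\cite{KRV} reached dimension four. Further examples are in~\cite{DDKN}. In all these constructions a hyperbolic base drives a system on a fibre of dimension at least two. The remaining case is stated by Dolgopyat, Kanigowski and Rodriguez Hertz~\cite[Section~1.2]{DKR} as a classical open question: is there a diffeomorphism in dimension three which preserves a smooth measure and is $K$ but not Bernoulli?

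We show that the answer is yes in the class $C^{1+\alpha}$, which is the setting of Pesin's theorem and of~\cite{DKR}. Our exponent $\alpha$ is small. The higher dimensional examples above are $C^\infty$, and we do not decide whether a three dimensional example can be $C^2$.

The paper of Haydn and Yang~\cite{HY} on return times uses the device, which goes back to Brin and Katok~\cite{BK}, of comparing Bowen balls with cylinders and of replacing a geometric set by the cluster of cylinders around it in the Hamming distance. There a cluster is shown to miss its own early iterates. Here the cluster around one large set is shown to miss another large set. This is a statement about finitely many cylinders and so it survives perturbations. It can therefore be combined with successive approximations in the manner of Anosov and Katok~\cite{AK}. Each approximating map leaves a family of closed surfaces invariant and is hyperbolic on them. From one step to the next the surfaces become better equidistributed, while the names of points on different surfaces stay far apart. This mechanism is modelled on Vershik's non-standard decreasing sequences of partitions~\cite{Ve}. The main work is to realise it by perturbations which preserve volume and are small in $C^{1+\alpha}$.

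Section~\ref{main} states the results. In Section~\ref{leaves} we introduce the approximating maps and show that their entropies are stable. Section~\ref{weights} contains a general perturbation result, Theorem~\ref{redistribute}, by which the invariant surfaces can be recombined with arbitrary weights. In Section~\ref{clusters} we choose the weights and deduce the main theorems.

\section{Main results}\label{main}

Let $F$ be an invertible measure preserving map of a Lebesgue probability space $(M,\mu)$. It has the {\em $K$ property} if $h(F,\cP)>0$ for every non-trivial finite partition $\cP$. It is {\em Bernoulli} if it is isomorphic to the shift on a sequence of independent, identically distributed random variables.

\begin{thm}\label{t1}
There exist $\alpha>0$, a closed connected orientable three dimensional manifold $M$ with a $C^\infty$ volume $\mu$, and a $C^{1+\alpha}$ diffeomorphism $F$ of $M$ preserving $\mu$, such that $(F,\mu)$ has the $K$ property and is not Bernoulli.
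\end{thm}

The failure of the Bernoulli property can be described directly. Given a finite partition $\cA$, the {\em name} of $y$ is the sequence $(y_j)$ of atoms with $F^jy\in y_j$. An {\em $n$-cylinder} is a set on which $y_0,\dots,y_{n-1}$ are prescribed. Put
$$
d_n^H(y,y')=\frac1n\#\{0\le j<n: y_j\ne y_j'\},\qquad
\cC_{\beta,n}(U)=\{y: d^H_n(y,U)<\beta\}.
$$
Following~\cite{HY} we call $\cC_{\beta,n}(U)$ the {\em cluster} around $U$.

Our manifold is $M=S\times\T$, where $\T=\R/\Z$ and $S$ is a closed surface of genus five. In Section~\ref{leaves} we describe an explicit area preserving $C^\infty$ diffeomorphism $B$ of $S$.

\begin{thm}\label{t2}
There exists $\alpha>0$ such that every $C^{1+\alpha}$ neighbourhood of $B\times\id$ contains a volume preserving diffeomorphism $F$ with the following properties.\\
(i) $F$ has the $K$ property.\\
(ii) There are a finite partition $\cA$, integers $n_k\to\infty$ and unions $U_k$ of $n_k$-cylinders with
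$$
\mu(U_k)\ge\frac13,\qquad \mu\big(\cC_{\frac13,n_k}(U_k)\big)\le\frac23 .
$$
\end{thm}

Both theorems are proved at the end of Section~\ref{clusters}.

\section{Entropy for maps with invariant leaves}\label{leaves}

\subsection{The surface map}
Take eight unit squares indexed by the quaternion group. Glue the right side of the square $g$ to the left side of $gi$, and its top to the bottom of $gj$. As the commutator of $i$ and $j$ has order two, the resulting translation surface (see~\cite{HS}) has four vertices, each of angle $4\pi$, and genus three. It consists of two horizontal cylinders of circumference $4$ and height $1$, and also of two such vertical cylinders. As in Thurston's construction~\cite{Th}, let $B$ be the product of the two affine multitwists in these cylinders, with derivative
$$
\begin{pmatrix}1&4\\0&1\end{pmatrix}\begin{pmatrix}1&0\\4&1\end{pmatrix}=\begin{pmatrix}17&4\\4&1\end{pmatrix}.
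$$
Let $S^\circ$ be the complement of the vertices. We use orthonormal flat coordinates $(x_1,x_2)$ on $S^\circ$ in which $DB=\mathrm{diag}(\lambda,\lambda^{-1})$, where $\lambda=9+4\sqrt5=17.94\ldots$

The first cohomology has rank six, so some primitive integer class vanishes on all four core curves. Represent it by a smooth map $\varphi$ to $\T$ which is zero near the vertices. Some loop in $S^\circ$ then has degree one under $\varphi$. On each cylinder $\varphi$ has a real lift, and the increment of this lift under the twist has integral zero and vanishes on the boundary of the cylinder. Hence
\begin{equation}\label{drift0}
\text{$\varphi\circ B-\varphi$ has a real lift with integral zero which vanishes near the vertices.}
\end{equation}

We remove the singularities by the blow-up of Katok and Lewis~\cite{KL}. Both multitwists map each first quadrant at a vertex into itself, so $B$ fixes the expanding rays. Let $(r,t)$ be polar coordinates at a vertex, with $t\in\R/4\pi\Z$ measured from such a ray, and put $s=r^2/2$. The area form is $ds\wedge dt$ and
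$$
B(t,s)=(\kappa(t),s/\kappa'(t)),
$$
where $\kappa$ is an odd smooth diffeomorphism of $\R/4\pi\Z$. Group the vertices in two pairs, use the coordinates $(-t,-s)$ at the second vertex of each pair, and glue along $s=0$. The two formulas then hold for both signs of $s$. This gives a closed orientable surface $S$ of genus five with a smooth area $dA$, normalised to have mass one, and $B$ is an area preserving $C^\infty$ diffeomorphism of $S$. The set $S\setminus S^\circ$ consists of two invariant circles, near which $\varphi=0$.

\subsection{Admissible pairs}
Write $y=(x,z)$ for points of $M=S\times\T$, and put $\mu=dA\,dz$, $M^\circ=S^\circ\times\T$ and $\Sigma=M\setminus M^\circ$. If $\tau:M\to\T$ is smooth and $\partial_z\tau>0$, then its level sets, the {\em leaves}, are finite covers of $S$. In $M^\circ$ they inherit the flat coordinates, whose coordinate fields we denote by $e_1,e_2$. If $F$ preserves $\tau$ and $M^\circ$, we write $LF$ for the matrix of its derivative along the leaves in this frame.

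We call $(F,\tau)$ {\em admissible} if:
\begin{itemize}
\item[(A1)] $F$ is a $C^\infty$ diffeomorphism which preserves $\mu$, $\tau\circ F=\tau$, and $\tau_*\mu$ is Lebesgue measure;
\item[(A2)] $\partial_z\tau>0$ and $\tau$ is homotopic to $az+b\varphi$ with coprime integers $a\ge1$ and $b$;
\item[(A3)] near $\Sigma$ we have $F=B\times\id$ and $\tau$ depends only on $z$;
\item[(A4)] the entries of $(LF)^{\pm1}-\mathrm{diag}(\lambda,\lambda^{-1})^{\pm1}$ have supremum norm less than $10^{-3}$;
\item[(A5)] $\varphi\circ F-\varphi$ has a smooth real lift which vanishes near $\Sigma$ and has mean zero on every leaf.
\end{itemize}
Means on the leaf $\{\tau=u\}$ are taken with respect to the smooth conditional measure $\mu_u$ of $\mu$. By~\eqref{drift0} the pair $(B\times\id,z)$ is admissible. By (A3) the matrix $LF$ is constant near $\Sigma$ and extends smoothly to $M$.

\begin{lemma}\label{bernoulli.leaves}
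If $(F,\tau)$ is admissible then $(F,\mu_u)$ is Bernoulli for every $u$. In particular $h(F^n,\cP)\to H(\cP|\tau)$ as $n\to\infty$ for every finite partition $\cP$.
\end{lemma}

\begin{proof}
We use the following case of the local ergodic theorem~\cite{KB,LW}. Suppose a $C^\infty$ area preserving diffeomorphism of a closed surface has an invariant open set of full measure with a continuous cone field which is mapped strictly into itself. Then its Lyapunov exponents are non-zero almost everywhere, and every point of this open set has a neighbourhood which lies mod $0$ in one ergodic component.

By (A4) this applies to the cones $|v_2|\le|v_1|$ on $\{\tau=u\}\cap M^\circ$, for every positive power of $F$. By (A2) this set is a cover of $S^\circ$ of degree $a$ with monodromy $\pm b\varphi_*$ mod $a$, so it is connected. Hence all powers of $F$ are ergodic for $\mu_u$. A smooth measure with non-zero exponents for which all powers are ergodic is Bernoulli~\cite{Pe}. The $K$ property of $\mu_u$ gives $h_{\mu_u}(F^n,\cP)\to H_{\mu_u}(\cP)$, and we integrate over $u$.
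\end{proof}

For admissible pairs we write $(F_q,\tau_q)\to(F,\tau)$ if $F_q\to F$ and $LF_q\to LF$ uniformly, and if the leaves of $\tau_q$, as local graphs over the flat surface $S^\circ$, have slopes bounded independently of $q$.

\begin{lemma}\label{entropy}
If $(F_q,\tau_q)\to(F,\tau)$, then for every finite partition $\cP$ and $n\ge1$
$$
\liminf_{q\to\infty}h(F_q^n,\cP)\ge h(F^n,\cP).
$$
\end{lemma}

\begin{proof}
We first show that for every $\delta>0$ there is a finite partition $\cQ$ with
\begin{equation}\label{uniform.partition}
h(F_q,\cQ)\ge h(F)-\delta\qquad\text{for all large }q .
\end{equation}
Fix $l\ge1$ and put $\psi=\log\|LF^l\|$. The exponents of $F$ are of the form $\chi,0,-\chi$, and by recurrence $\chi$ may be computed in the flat metric. Ruelle's inequality thus gives $l\,h(F)\le\int\psi\,d\mu$.

Call an arc in a leaf of $\tau_q$ {\em unstable} if it lies in $M^\circ$ and is tangent to the cone $|v_2|\le|v_1|$. Its {\em width} is $\int|dx_1|$. The map $F_q$ sends unstable arcs to unstable arcs and multiplies widths by at most $18$. Even the cone $|v_2|\le2v_1$ is mapped into $|v_2|\le v_1$. So the first row $(p_1,p_2)$ of $LF_q^l$ satisfies $p_1\ge2|p_2|$ and $\|LF_q^l\|\le3p_1$. Moreover $\psi$ is Lipschitz in the flat metric, and $LF_q^l\to LF^l$ uniformly. Hence there is an absolute constant $C_0$ with the following property. If $\eta$ is small and $q$ is large, then $F_q^l$ multiplies the width of every unstable arc through $y$ of width at most $2\eta$ by at least $e^{\psi(y)-C_0}$.

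Cut the eight squares into small squares of side $\eta$, and let $\cQ$ consist of their products with $\T$. An unstable arc of width at most $36\eta$ with both ends in one atom has width at most $2\eta$, as one sees by projecting to $\R^2/\Z^2$. Let $\zeta$ be the partition into the lifts, to leaves of $\tau_q$, of the segments in direction $e_1$ across the small squares. Suppose $y'\in\zeta(y)$ lies in the same $(jl+1)$-cylinder of $(F_q,\cQ)$ as $y$. By induction the arc from $y$ to $y'$ keeps width at most $2\eta$ for $jl$ iterates, that is, it stays in a Bowen ball about $y$. The conditional measure of the cylinder on $\zeta(y)$ is therefore at most
$$
\frac{C_q}{\mathrm{width}\,\zeta(y)}\exp\Big(-\sum_{i<j}\big(\psi(F_q^{il}y)-C_0\big)\Big).
$$
The logarithm of the width of $\zeta(y)$ is integrable. We take logarithms, integrate and let $j\to\infty$ to get $l\,h(F_q,\cQ)\ge\int\psi\,d\mu-C_0$. For $l>C_0/\delta$ this is~\eqref{uniform.partition}.

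Now put $\cR_q^j=\bigvee_{i<nj}F_q^{-i}\cQ$ and $\cP_q^j=\bigvee_{i<j}F_q^{-ni}\cP$, and define $\cR^j,\cP^j$ in the same way for $F$. By subadditivity
$$
h(F_q^n,\cP)\ge n\,h(F_q,\cQ)-\frac1jH(\cR_q^j|\cP_q^j)
$$
for every $j$. As $q\to\infty$ the conditional entropy tends to $H(\cR^j|\cP^j)$. Moreover $\lim_j\frac1jH(\cR^j|\cP^j)\le n\,h(F)-h(F^n,\cP)$. The lower limit in the lemma is thus at least $h(F^n,\cP)-n\delta$.
\end{proof}

\section{Leaves can be recombined with arbitrary weights}\label{weights}

A {\em weight} is a positive $C^\infty$ function $w(\theta,u)$ on $\T^2$ with $\int w\,d\theta\equiv1$ and $\int w\,du\equiv1$.

\begin{thm}\label{redistribute}
There exists $\alpha>0$ with the following property. For every admissible pair $(F,\tau)$ and every weight $w$ there are admissible pairs $(F_q,\tau_q)\to(F,\tau)$ such that\\
(i) $F_q\to F$ in $C^{1+\alpha}$;\\
(ii) the conditional measures $\mu^q_\theta$ on the leaves $\{\tau_q=\theta\}$ converge weakly, uniformly in $\theta$, to
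$$
\Omega_\theta=w(\theta,\tau)\,\mu=\int w(\theta,u)\,\mu_u\,du .
$$
\end{thm}

We first write down new leaves and correct $F$ so that it preserves them (Lemma~\ref{correction}). The correction has size $1/q$ and oscillates with frequency $q$, so it need not be small in $C^1$. We then use the hyperbolicity along the leaves to conjugate most of the oscillation away (Lemma~\ref{reduction}).

Fix $(F,\tau)$ and $w$. Let $q$ be a large multiple of the integer $a$ in (A2) and put $\eps=1/q$. Constants $C$ may depend on $F,\tau,w$ but not on $q$. An object which depends on $(y,\theta)\in M\times\T$ is $\cO(\eps^i)$ if for every $j$ its $C^j$ norm is at most $C_j\eps^i$. We embed $M$ in a Euclidean space in order to write expansions of maps. A vector field is {\em leafwise} if it is tangent to the leaves of $\tau$. We put $N=(\partial_z\tau)^{-1}\partial_z$ and $e(t)=e^{2\pi it}$.

\subsection{The new leaves}
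Put $\Xi(\theta,u)=\int_0^\theta(w(\theta',u)-1)\,d\theta'$, which is a real function on $\T^2$, and
$$
\xi_\theta=q\tau+\varphi-\Xi(\theta,\tau):M\to\T .
$$
Since $\theta\mapsto\theta+\Xi(\theta,u)$ is a diffeomorphism of $\T$, the equation $\xi_\theta(y)=\theta$ has a unique solution $\theta=\tau'(y)$. It satisfies
\begin{equation}\label{dtau}
w\,d\tau'=(q-\partial_u\Xi)\,d\tau+d\varphi,\qquad |D^j\tau'|\le C_jq^j ,
\end{equation}
where $w$ and $\partial_u\Xi$ are evaluated at $(\tau',\tau)$. The map $\tau'$ is homotopic to $a'z+b'\varphi$ with $a'=qa$ and $b'=qb+1$. These integers are coprime because $a$ divides $q$.

By (A2) there is a smooth coordinate $v_0\in\T$ on the vertical circles with $\tau=av_0+b\varphi$. For each $\theta$ we use the coordinates $(x,v)$ with $v=v_0-\eps\,\Xi(\theta,\tau)/a$. This change of coordinates and its inverse are $\cO(1)$. We have
$$
\xi_\theta=a'v+b'\varphi ,
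$$
and $av+b\varphi$ is a function of $\theta$ and $\tau$. Write $\Omega_\theta=\omega\,dA\,dv$, and define a measure $\sigma_\theta$ on $\{\tau'=\theta\}=\{\xi_\theta=\theta\}$ by
$$
\int\psi\,d\sigma_\theta=\int_S\ \frac1{a'}\sum_{v:\ a'v+b'\varphi(x)=\theta}(\psi\omega)(x,v)\ dA(x).
$$
It belongs to a continuous disintegration of $\Omega_\theta$ over $\xi_\theta$. So it is invariant under every diffeomorphism which preserves both $\Omega_\theta$ and $\xi_\theta$. On its support $\omega/a'=w/\partial_z\xi_\theta=1/\partial_z\tau'$ by~\eqref{dtau}, and the inner sum is a Riemann sum with $a'$ equally spaced points. These two facts give
\begin{equation}\label{sigma}
\mu=\int\sigma_\theta\,d\theta,\qquad
\int\psi_\theta\,d\sigma_\theta=\int\psi_\theta\,d\Omega_\theta+\cO(\eps)\quad\text{if }\psi_\theta=\cO(1).
\end{equation}

To correct $F$ we have to solve a divergence equation along these long leaves. For complex vector fields on $S$ put $D_\beta Z=\dv Z-2\pi i\beta\,d\varphi(Z)$.

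\begin{lemma}\label{divergence}
For every compact $K\subset S^\circ$ there is a compact $K'\subset S^\circ$ with the following property. If $0<|\beta|\le\frac12$ and $g$ is smooth and supported in $K$, then $D_\beta Z=g$ has a solution supported in $K'$ which depends linearly on $g$ and satisfies
$$
\|Z\|_{C^j}\le C_j\Big(\|g\|_{C^j}+\frac1{|\beta|}\Big|\int g\,dA\Big|\Big)
$$
with $C_j$ independent of $\beta$. If $\beta=0$ and $\int g\,dA=0$, the same holds without the last term.
\end{lemma}

\begin{proof}
On a disc, a function with integral zero and support in a given compact set is the divergence of a compactly supported field, which depends on it linearly and boundedly in every $C^j$. If $\tilde\varphi$ is a real lift of $\varphi$ on the disc, then $D_\beta(e(\beta\tilde\varphi)Z)=e(\beta\tilde\varphi)\dv Z$.

Fix a small disc $U_0\subset S^\circ$, a lift $\varphi_0$ on it and a bump function $g_0$ in $U_0$ of integral one. Cover $K$ by finitely many discs $U_i\subset S^\circ$ which contain $U_0$. Let $\varphi_i$ be the lifts which extend $\varphi_0$, and let $\chi_i$ be a subordinate partition of unity. Applying the preceding remarks in each $U_i$ we get
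$$
g=D_\beta Z_1+I\,e(\beta\varphi_0)g_0,\qquad I=\sum_i\int e(-\beta\varphi_i)\chi_ig\,dA .
$$
Here $\|Z_1\|_{C^j}\le C_j\|g\|_{C^j}$ and $|I-\int g\,dA|\le C|\beta|\,\|g\|_{C^0}$. This settles the case $\beta=0$.

Next move the bump $g_0$ through a chain of discs along a loop of degree one, continuing the lift $\varphi_0$. This gives $(1-e(\beta))\,e(\beta\varphi_0)g_0=D_\beta Z_2$ with $\|Z_2\|_{C^j}\le C_j$. As $|1-e(\beta)|\ge4|\beta|$, the field $Z=Z_1+I(1-e(\beta))^{-1}Z_2$ is as required.
\end{proof}

\begin{lemma}\label{correction}
There is a smooth family of diffeomorphisms $G_\theta$, $\theta\in\T$, equal to the identity outside a compact subset of $M^\circ$ which does not depend on $q$, such that\\
(i) $G_\theta F$ preserves $\xi_\theta$ and $\Omega_\theta$;\\
(ii) $\varphi\circ G_\theta F-\varphi$ has a real lift which vanishes near $\Sigma$ and has $\sigma_\theta$-integral zero;\\
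(iii) $G_\theta=\id+\eps(Y+X_\theta)+\cO(\eps^2)$, where the fields $Y$ and $X_\theta$ are $\cO(1)$ and vanish outside the same compact set, $Y$ does not depend on $\theta$, and $X_\theta$ is leafwise with $\int X_\theta\,w(\theta,\tau)\,d\theta=0$.
\end{lemma}

\begin{proof}
Let $\rho$ be the lift in (A5) composed with $F^{-1}$. It has mean zero on the leaves of $\tau$, and $\xi_\theta\circ F^{-1}=\xi_\theta-\rho$. Put $G^0(x,v)=(x,v-\eps\rho/a)$. Then $G^0F$ preserves $\xi_\theta$. As $F$ preserves $\Omega_\theta$ we have
$$
(G^0F)_*\Omega_\theta=G^0_*\Omega_\theta=(\omega+g)\,dA\,dv ,
$$
where $g=\cO(\eps)$ is supported in $K\times\T$ for a fixed compact $K\subset S^\circ$.

\vspace{3mm}
\noindent\textbf{The divergence equation:}
Put $\gamma=b'/a'=(b+\eps)/a$. If $Z(x,v)\in T_xS$, then the field $\tilde Z=Z-\gamma\,d\varphi(Z)\,\partial_v$ annihilates $\xi_\theta$. Its divergence with respect to $dA\,dv$ is $\dv_xZ-\gamma\,\partial_v\,d\varphi(Z)$. We claim that this equals $g$ for some $Z=\cO(\eps)$ supported in $K'\times\T$.

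Write $n\gamma=k_n+\beta_n$ with $k_n\in\Z$ and $|\beta_n|\le\frac12$, and expand
$$
g=\sum_ng_n(x)\,e(nv+k_n\varphi),\qquad Z=\sum_nZ_n(x)\,e(nv+k_n\varphi).
$$
The equation becomes $D_{\beta_n}Z_n=g_n$. Call a sequence {\em negligible} if each of its $C^j$ norms, including derivatives in $\theta$, is at most $C_{j,p}\,\eps(1+|n|)^{-p}$ for every $p$. Since $|k_n|\le C|n|$, the sequence $g_n$ is negligible. Put $I_n=\int g_n\,dA$. By Lemma~\ref{divergence} it suffices to show that $I_n=0$ when $\beta_n=0$, and that $I_n/\beta_n$ is negligible otherwise.

If $\beta_n=0$ then $a'$ divides $n$ and $e(nv+k_n\varphi)$ is a function of $\xi_\theta$. As $G^0F$ preserves $\xi_\theta$ we get $I_n=0$. If $\beta_n\ne0$ and $|n|\ge q/2$, then $|\beta_n|^{-1}\le a'\le2a|n|$. If $|n|<q/2$ and $a$ does not divide $n$, then $|\beta_n|\ge\frac1{2a}$. In the remaining case $n=an'$ with $0<|n|<q/2$, we have $\beta_n=\eps n'$, $k_n=bn'$ and
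$$
I_n=\int e(-n'(av+b\varphi))\,\big(e(\eps n'\rho)-1-2\pi i\eps n'\rho\big)\,d\Omega_\theta .
$$
The linear term could be inserted because $av+b\varphi$ and $w(\theta,\tau)$ are constant on the leaves of $\tau$, where $\rho$ has mean zero. The bracket is $(\eps n')^2\cO(1)$ uniformly in $n'$. Repeated integration by parts in $v$ shows that $I_n/\beta_n$ is negligible. Taking the real part of $Z$ proves the claim.

\vspace{3mm}
\noindent\textbf{Proof of (i) and (ii):}
As in Moser's argument~\cite{Mo}, let $G^1$ be the time one map of the time dependent field $\tilde Z/(\omega+(1-t)g)$. It preserves $\xi_\theta$ and carries the density $\omega+g$ to $\omega$. Thus $G^1G^0=\id+\cO(\eps)$ satisfies (i).

Let $d(\theta)$ be the $\sigma_\theta$-integral of the lift of $\varphi\circ G^1G^0F-\varphi$ which vanishes near $\Sigma$. By (A5) and~\eqref{sigma} we have $d(\theta)=\cO(\eps)$. Choose a divergence free field $W$ on $S$ with $\int d\varphi(W)\,dA=1$, supported in an annulus in $S^\circ$ on which $\varphi$ has non-zero degree. The flow of $\tilde W/\omega$ preserves $\xi_\theta$ and $\Omega_\theta$, and $\int d\varphi(\tilde W/\omega)\,d\sigma_\theta=1$. Let $G^2$ be its time $-d(\theta)$ map. Mean increments of $\varphi$ add under composition of maps which preserve $\sigma_\theta$. Hence $G_\theta=G^2G^1G^0$ satisfies (i) and (ii).

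\vspace{3mm}
\noindent\textbf{Proof of (iii):}
Write $G_\theta=\id+\eps Y_\theta+\cO(\eps^2)$ with the vector field $Y_\theta(y)=\eps^{-1}\exp_y^{-1}(G_\theta y)=\cO(1)$. The identity $\xi_\theta\circ G_\theta-\xi_\theta=-\rho$ holds also for the real lifts which vanish near $\Sigma$, and it gives $d\tau(Y_\theta)=-\rho+\cO(\eps)$. The field $X'_\theta=Y_\theta-d\tau(Y_\theta)N$ is leafwise. Put $\bar X=\int X'_\theta\,w(\theta,\tau)\,d\theta$, $X_\theta=X'_\theta-\bar X$ and $Y=\bar X-\rho N$.
\end{proof}

\subsection{Removing the oscillation}
Fix a collar $\{|s|<s_0\}$ of $\Sigma$ on which $\varphi=0$ and (A3) holds. For a function $\Psi$ supported in the collar put $J\Psi=\partial_s\Psi\,\partial_t-\partial_t\Psi\,\partial_s$. The flow of $J\Psi$ preserves $\mu$, $\varphi$ and $\tau$, and hence also $\xi_\theta$ and $\Omega_\theta$.

From now on constants $C$ are also independent of a large integer $k$. The letter $\Lambda>4$ denotes an {\em absolute} constant, independent of $F,\tau,w$, which we enlarge finitely many times. The next lemma rests on the splitting of a field into a stable and an unstable part, as in the usual proof of structural stability.

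\begin{lemma}\label{reduction}
For every large $k$ there are leafwise fields $V_\theta$ and functions $\Psi_\theta$ supported in the collar such that, with
$$
R_\theta=X_\theta+V_\theta-F_*V_\theta-J\Psi_\theta ,
$$
the following hold.\\
(i) $\int V_\theta\,w(\theta,\tau)\,d\theta=0$, and $V_\theta,\Psi_\theta$ vanish where $|s|<C^{-1}\Lambda^{-k}$.\\
(ii) The $C^5$ norms of $V,\Psi,R$ on $M\times\T$ are at most $C\Lambda^k$.\\
(iii) $|\partial_\theta^jR_\theta|\le C4^{-k}$ for $j=0,1,2$, in a fixed smooth metric on $M$.
\end{lemma}

\begin{proof}
For a leafwise field $X=X^1e_1+X^2e_2$ with compact support in $M^\circ$ put
$$
\cT X=F_*^{-1}(X^1e_1)+F_*(X^2e_2),\qquad \mathcal SX=F_*^{-1}(X^1e_1)-X^2e_2 .
$$
Then $\cT X-X=\mathcal SX-F_*\mathcal SX$. So $V_\theta=\sum_{i<k}\mathcal S\cT^iX_\theta$ satisfies
$$
X_\theta+V_\theta-F_*V_\theta=\cT^kX_\theta .
$$
Both operators commute with multiplication by functions of $\tau$, which gives the first part of (i). Since $F$ is linear near $\Sigma$, the fields $\cT^iX_\theta$ with $i\le k$ vanish where $r<C^{-1}\lambda^{-k}$.

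Let $\|X\|=\sum_i\sup|X^i|$ and $\|\nabla X\|=\sum_i\sup|\nabla X^i|$, with the flat gradient along the leaves. By (A4)
$$
\|\cT X\|\le\tfrac1{17}\|X\|,\qquad \|\nabla\cT X\|\le\tfrac{18}{17}\|\nabla X\|+C\|X\| ,
$$
and consequently
\begin{equation}\label{contraction}
\|\cT^kX_\theta\|\le C16^{-k},\qquad\|\nabla\cT^kX_\theta\|\le C2^k .
\end{equation}
Away from $\Sigma$ this is enough, but near $\Sigma$ the flat metric degenerates.

In the collar write $\cT^kX_\theta=X^t\partial_t+X^s\partial_s$. Polar coordinates and~\eqref{contraction} give
$$
|X^s|\le C16^{-k},\qquad|X^t|\le C16^{-k}|s|^{-1/2},\qquad|\partial_tX^t|\le C2^k .
$$
For the last bound we used that $\cT^kX_\theta$ vanishes near $r=0$, so that its flat length is at most $C2^kr$. Let $0\le\chi\le1$ be a smooth function supported in $(-1,1)$ and equal to one on $[-\frac12,\frac12]$. Put
$$
\Psi_\theta(t,s,z)=\chi(s/s_0)\int_0^s\chi(16^ks')\,X^t(t,s',z)\,ds' .
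$$
The integral is at most $C16^{-k}$ in absolute value. Hence for large $k$
$$
|X^t-\partial_s\Psi_\theta|\le(1-\chi(16^ks))|X^t|+C16^{-k}\le C4^{-k},\qquad
|\partial_t\Psi_\theta|\le C16^{-k}2^k .
$$
This proves (iii) for $j=0$. The whole construction is linear in $X_\theta$ and commutes with $\partial_\theta$, so (iii) holds for $j=1,2$ as well. The statement about supports in (i) is also clear.

For (ii) we use on $M^\circ$ the local coordinates $(x_1,x_2,C_1\tau)$. In these coordinates all derivatives of $F^{\pm1}$ are bounded. If $C_1$ is large enough, depending on $F$, then by (A4) the first derivatives have norm at most $20$. The supremum $[X]_j$ of the derivatives of order $j$ therefore obeys $[\cT X]_j\le20^j[X]_j+C_j\sum_{i<j}[X]_i$. By induction $[\cT^kX_\theta]_j\le C_j21^{jk}$. On the set $r\ge C^{-1}\lambda^{-k}$, passing to the coordinates $(t,s,z)$ costs a constant times a fixed power of $\lambda^k$. The cut-off in $\Psi_\theta$ costs a fixed power of $16^k$. This gives (ii) with an absolute $\Lambda$.
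\end{proof}

\begin{proof}[Proof of Theorem~\ref{redistribute}]
We take $k=[\log q/(2\log\Lambda)]$ with the final value of $\Lambda$, so that $\eps\Lambda^k\le q^{-1/2}$.

\vspace{3mm}
\noindent\textbf{The conjugacy:}
By Lemma~\ref{reduction}(i) the leafwise field $U_\theta=\int_0^\theta V_{\theta'}\,w(\theta',\tau)\,d\theta'$ is periodic in $\theta$. Put $\hat U(y)=U_{\tau'(y)}(y)$ and
$$
\hat V=\eps^2\big([N,\hat U]+(\dv N)\,\hat U-(\dv\hat U)\,N\big),
$$
with divergences taken with respect to $\mu$. The identity $\dv[N,\hat U]=N\dv\hat U-\hat U\dv N$ shows that $\dv\hat V=0$. So the time one map $H$ of $\hat V$ preserves $\mu$.

We have $d\tau(N)=1$ and $d\varphi(N)=d\tau(V_\theta)=0$. Thus by~\eqref{dtau}, at $\theta=\tau'(y)$,
$$
[N,\hat U]=[N,U_\theta]+(q-\partial_u\Xi)V_\theta,\qquad \dv\hat U=\dv U_\theta+d\varphi(V_\theta).
$$
Therefore $\hat V(y)$ is the value at $\theta=\tau'(y)$ of a field $V'_\theta=\eps V_\theta+\eps^2V_\theta''$ with $\|V''\|_{C^4}\le C\Lambda^k$. Add to $V'_\theta$ the $\theta$-component
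$$
w^{-1}\big((q-\partial_u\Xi)\,d\tau(V'_\theta)+d\varphi(V'_\theta)\big).
$$
By~\eqref{dtau} the resulting field on $M\times\T$ is tangent to the graph $\Gamma$ of $\tau'$. Its $C^4$ norm is at most $C\eps\Lambda^k$, because $d\tau(V'_\theta)=\eps^2d\tau(V''_\theta)$. Its time one map $\mathbf H$ preserves $\Gamma$, and acts there as $H$ when $\Gamma$ is identified with $M$.

\vspace{3mm}
\noindent\textbf{The map $F_q$:}
Let $E_\theta$ be the time one map of $-\eps J\Psi_\theta$. On $M\times\T$ put $\mathbf F=F\times\id$ and $\mathbf G(y,\theta)=(E_\theta G_\theta y,\theta)$. By Lemma~\ref{correction}(i) the diffeomorphism $\mathbf{GF}$ preserves $\Gamma$. It induces a $C^\infty$ diffeomorphism $F'$ of $M$ which preserves $\tau'$ and every $\sigma_\theta$, and thus preserves $\mu$ by~\eqref{sigma}. We define
$$
F_q=HF'H^{-1},\qquad\tau_q=\varsigma\circ\tau'\circ H^{-1},\qquad\text{where }\varsigma(\theta)=\int_0^\theta\sigma_{\theta'}(M)\,d\theta' .
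$$
This pair satisfies (A1). Both $H$ and the circle diffeomorphism $\varsigma$ tend uniformly to the identity, so part~(ii) of the theorem follows from~\eqref{sigma}.

\vspace{3mm}
\noindent\textbf{Estimate of $F_q-F$:}
The map $F_q$ is the restriction to $\Gamma$ of
$$
\big(\mathbf H\circ\mathbf G\circ(\mathbf F\mathbf H^{-1}\mathbf F^{-1})\big)\circ\mathbf F .
$$
Each of the three maps in the bracket is within $C\eps\Lambda^k$ of the identity in $C^3(M\times\T)$. So their displacements add, up to an error of $C^2$ norm at most $C\eps^2\Lambda^k$ after enlarging $\Lambda$. To this accuracy the $M$-components of the displacements are $\eps V_\theta$, $\eps(Y+X_\theta-J\Psi_\theta)$ and $-\eps F_*V_\theta$. Hence
$$
F_q(y)=F(y)+\eps Y(Fy)+\eps R_{\tau'(y)}(Fy)+\eps^2R'(y,\tau'(y)),\qquad\|R'\|_{C^2}\le C\Lambda^k .
$$
We differentiate, using~\eqref{dtau}. If all derivatives of $R$ fall on $\theta$ we apply Lemma~\ref{reduction}(iii), and otherwise Lemma~\ref{reduction}(ii). This yields
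$$
\|F_q-F\|_{C^1}\le C(4^{-k}+\eps\Lambda^k),\qquad\|F_q-F\|_{C^2}\le Cq\,(4^{-k}+\eps\Lambda^k).
$$
By interpolation
$$
\|F_q-F\|_{C^{1+\alpha}}\le Cq^\alpha\big(q^{-\log2/\log\Lambda}+q^{-1/2}\big).
$$
Part~(i) follows with the absolute constant $\alpha=\log2/(2\log\Lambda)$.

\vspace{3mm}
\noindent\textbf{Admissibility:}
Property (A3) holds because near $\Sigma$ the maps $H,E_\theta,G_\theta$ are the identity and $\tau'$ is a function of $\tau$. Property (A5) holds for $F'$ on the leaves of $\tau'$ by Lemma~\ref{correction}(ii). It passes to $F_q$, since $\varphi\circ H-\varphi$ has a real lift vanishing near $\Sigma$ and the conjugacy adds only the coboundary of this lift.

Let $H_\theta$ be the $M$-component of $\mathbf H(\cdot,\theta)$. The leaves of $\tau_q$ are the sets $H_\theta(\{\xi_\theta=\theta\})$, and
$$
F_q\circ H_\theta=H_\theta E_\theta G_\theta F\qquad\text{on }\{\xi_\theta=\theta\}.
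$$
The maps $H_\theta,E_\theta,G_\theta$ are within $C\eps\Lambda^k$ of the identity in $C^2(M)$, and they equal the identity where $|s|<C^{-1}\Lambda^{-k}$. After enlarging $\Lambda$ they are therefore within $C\eps\Lambda^k$ of the identity also in the $C^1$ norm of the flat coordinates $(x_1,x_2,z)$. Moreover $\eps\,d\xi_\theta=(1-\eps\partial_u\Xi)\,d\tau+\eps\,d\varphi$. So in these coordinates the tangent planes of the leaves of $\tau_q$ converge uniformly to those of $\tau$, and $LF_q\to LF$ uniformly.

For large $q$ this gives (A4), and it shows that the leaves are transverse to the vertical circles. As $\tau_q$ is a submersion homotopic to $a'z+b'\varphi$, we obtain (A2). It also shows that $(F_q,\tau_q)\to(F,\tau)$.
\end{proof}

\section{Clusters of cylinders and the Bernoulli property}\label{clusters}

For shift invariant measures $\nu,\nu'$ on sequences over a finite alphabet, Ornstein's distance $\bar d(\nu,\nu')$ is the minimum, over shift invariant joinings, of the probability that the zeroth symbols differ. A weak limit of joinings is a joining, so $\bar d$ is lower semicontinuous for weak convergence.

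Let $m\ge32$ be a power of two. Divide $\T$ into $4m^2$ equal intervals $I^m_i$, and let $J_i^m$ be the closed middle part of $I_i^m$ of relative length $1-\frac1m$. We fix once and for all the partition $\cA=\{S\times I_i^{32}\}$. For an admissible pair let $\nu_u$ be the distribution of the $\cA$-name under $\mu_u$. It is ergodic by Lemma~\ref{bernoulli.leaves}. We call the pair {\em $(m,c)$-separated} if
$$
\bar d(\nu_u,\nu_{u'})\ge c\qquad\text{whenever }u\in J_i^m,\ u'\in J_j^m,\ i\ne j .
$$
The pair $(B\times\id,z)$ is $(32,1)$-separated.

\begin{lemma}\label{gap}
If $(F,\tau)$ is $(m,\frac12)$-separated, then for all large $n$ there is a union $U$ of $n$-cylinders with $\mu(U)>\frac13$ and $\mu(\cC_{\frac13,n}(U))<\frac23$.
\end{lemma}

\begin{proof}
By the theorems of Birkhoff, Egorov and Lusin there are compact sets
$$
K_1\subset\tau^{-1}\Big(\bigcup_{i\le2m^2}J_i^m\Big),\qquad K_2\subset\tau^{-1}\Big(\bigcup_{i>2m^2}J_i^m\Big)
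$$
of measure greater than $\frac13$, on which $\nu_{\tau(y)}$ is continuous in $y$ and is the uniform limit of the empirical measures of the name of $y$. Suppose that for infinitely many $n$ a point of $K_1$ and a point of $K_2$ have $d_n^H$-distance less than $\frac13$. Along a subsequence these points converge to some $y\in K_1$ and $y'\in K_2$, and their joint empirical measures converge to a joining of $\nu_{\tau(y)}$ and $\nu_{\tau(y')}$. This gives $\bar d(\nu_{\tau(y)},\nu_{\tau(y')})\le\frac13$, a contradiction. So for large $n$ the union $U$ of the $n$-cylinders which meet $K_1$ has a cluster disjoint from $K_2$.
\end{proof}

\begin{lemma}\label{step}
Let $(F,\tau)$ be $(m,c)$-separated with $c>0$. There is a weight $w$ for which the pairs $(F_q,\tau_q)$ of Theorem~\ref{redistribute} are $(2m,c(1-\frac5m))$-separated for large $q$ and satisfy
\begin{equation}\label{variance}
\limsup_{q\to\infty}\Big\|\mathbb E(\psi|\tau_q)-\int\psi\,d\mu\Big\|_{L^2}\le\frac3{\sqrt m}\,\|\psi\|_\infty
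\end{equation}
for every continuous function $\psi$ on $M$.
\end{lemma}

\begin{proof}
Let $\mathbb F$ be the field with $4m$ elements and let $D\subset\mathbb F$ have $m$ elements. We index the intervals $I_i^m$ by the points of $D\times\mathbb F$. We index the $16m^2$ intervals $I^{2m}_\ell$ by the {\em lines} $\ell$, that is, by the graphs over $D$ of the affine maps of $\mathbb F$. Two lines share at most one point, and every point lies on $4m$ lines.

Put $w_0=4m$ on $I_\ell^{2m}\times I_i^m$ if $i\in\ell$, and $w_0=0$ otherwise. Both marginals of $w_0$ equal one. Convolution with a positive smooth approximate identity gives a weight $w$ with
\begin{equation}\label{w0}
\int|w(\theta,u)-w_0(\theta,u)|\,du\le\frac1m\qquad\text{for }\theta\in\bigcup_\ell J_\ell^{2m}.
\end{equation}

\vspace{3mm}
\noindent\textbf{Separation:}
Put $\bar\nu_\theta=\int w(\theta,u)\,\nu_u\,du$, and let $\theta\in J^{2m}_\ell$, $\theta'\in J^{2m}_{\ell'}$ with $\ell\ne\ell'$. Decompose a joining of $\bar\nu_\theta$ and $\bar\nu_{\theta'}$ into ergodic components. By uniqueness of the ergodic decomposition, the first marginal of a component is distributed as $\nu_u$ with $u$ of density $w(\theta,\cdot)$, and likewise for the second marginal.

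By~\eqref{w0}, outside an event of probability at most $\frac2m+\frac1{2m}$ the first marginal is some $\nu_u$ with $u\in J_i^m$ and $i\in\ell\setminus\ell'$. Outside an event of probability at most $\frac1m+\frac1{2m}$ the second is some $\nu_{u'}$ with $u'\in J_j^m$ and $j\in\ell'$. Hence
$$
\bar d(\bar\nu_\theta,\bar\nu_{\theta'})\ge c\Big(1-\frac4m\Big).
$$
The cylinders of $F$ have boundaries of volume zero, $\Omega_\theta$ is absolutely continuous, and $F_q\to F$ uniformly. So by Theorem~\ref{redistribute}(ii) the distribution of the $F_q$-name under $\mu^q_{\theta_q}$ tends to $\bar\nu_\theta$ whenever $\theta_q\to\theta$. The separation now follows from the lower semicontinuity of $\bar d$ and the compactness of the intervals $J_\ell^{2m}$.

\vspace{3mm}
\noindent\textbf{Equidistribution:}
Let $\|\psi\|_\infty=1$. By Theorem~\ref{redistribute}(ii) the left side of~\eqref{variance} is the standard deviation of $\int w(\theta,u)\,\mu_u(\psi)\,du$ for uniformly distributed $\theta$. The values of a random affine map at two different points are independent. So with $w_0$ in place of $w$ this integral is an average of $m$ pairwise independent variables bounded by one, and its standard deviation is at most $m^{-1/2}$. By~\eqref{w0} the passage from $w_0$ to $w$ adds at most $\frac1m+2(2m)^{-1/2}$. The sum is less than $3m^{-1/2}$.
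\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $\alpha$ be as in Theorem~\ref{redistribute}. Let $\delta>0$ be so small that every map within $C^{1+\alpha}$ distance $\delta$ of $B\times\id$ is a diffeomorphism in the given neighbourhood. Fix continuous functions $\psi_i$ with $\|\psi_i\|_\infty\le1$ which span a dense subspace of $L^2(\mu)$. Fix also finite partitions $\cP_i$ which are dense for the Rokhlin metric $H(\cP|\cP')+H(\cP'|\cP)$.

We construct, for $k\ge5$, admissible pairs $(F_{(k)},\tau_{(k)})$ which are $(2^k,c_k)$-separated, where $c_5=1$ and $c_{k+1}=c_k(1-5\cdot2^{-k})$. Note that $c_k\ge\frac{11}{16}$ for all $k$. We begin with $(B\times\id,z)$.

Suppose the $k$th pair is given. Lemma~\ref{gap} provides $n_k\ge k$ and a union of $n_k$-cylinders. Let $\mathcal W_k$ be the set of words of length $n_k$ which label its non-empty cylinders. Let $\mathcal W_k'$ be the set of words at Hamming distance less than $\frac13$ from $\mathcal W_k$. Then $F=F_{(k)}$ satisfies
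\begin{equation}\label{keep1}
\mu\big(y_0\cdots y_{n_k-1}\in\mathcal W_k\big)>\frac13,\qquad\mu\big(y_0\cdots y_{n_k-1}\in\mathcal W'_k\big)<\frac23 ,
\end{equation}
where the names are taken with respect to $F$. By Lemma~\ref{bernoulli.leaves} there is an $l_k$ such that $F=F_{(k)}$ also satisfies
\begin{equation}\label{keep2}
h(F^{l_k},\cP_i)>H(\cP_i|\tau_{(k)})-\frac1k\qquad\text{for }i\le k .
\end{equation}
For the next pair we take $(F_q,\tau_q)$ from Lemma~\ref{step}, with $q$ so large that
\begin{itemize}
\item the pair is $(2^{k+1},c_{k+1})$-separated;
\item $\|F_{(k+1)}-F_{(k)}\|_{C^{1+\alpha}}<2^{-k}\delta$;
\item $\|\mathbb E(\psi_i|\tau_{(k+1)})-\int\psi_i\,d\mu\|_{L^2}\le4\cdot2^{-k/2}$ for $i\le k$;
\item the finitely many inequalities~\eqref{keep1} and~\eqref{keep2} recorded so far hold for $F_{(k+1)}$.
\end{itemize}
The last requirement can be met because these strict inequalities hold for $F_{(k)}$ by induction, the measures of cylinders are continuous under uniform convergence, and Lemma~\ref{entropy} applies.

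The maps $F_{(k)}$ converge in $C^{1+\alpha}$ to a volume preserving diffeomorphism $F$ in the given neighbourhood. It satisfies all inequalities~\eqref{keep1} in their non-strict form, which proves (ii).

The entropy of a fixed partition is an infimum of continuous functions of the map, and so it is upper semicontinuous. Hence $F$ also satisfies all inequalities~\eqref{keep2} in their non-strict form. By density $\mathbb E(\psi|\tau_{(k)})\to\int\psi\,d\mu$ in $L^2$ for every $\psi\in L^2(\mu)$, and therefore $H(\cP_i|\tau_{(k)})\to H(\cP_i)$. We conclude that
$$
\sup_lh(F^l,\cP)=H(\cP)
$$
for every $\cP=\cP_i$. Both sides are Lipschitz for the Rokhlin metric, so this holds for every finite partition. Since $h(F^l,\cP)\le l\,h(F,\cP)$, every non-trivial finite partition has positive entropy. This proves (i).
\end{proof}

It remains to see that property (ii) cannot occur in a Bernoulli system. This is a weak form of the blowing-up property of Marton and Shields~\cite{MS}, and we include the short argument.

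\begin{proof}[Proof of Theorem~\ref{t1}]
Let $F$, $\cA$ and $U_k$ be as in Theorem~\ref{t2}, and put $\Phi_k(y)=d^H_{n_k}(y,U_k)$. Each of the events $\{\Phi_k=0\}$ and $\{\Phi_k\ge\frac13\}$ has measure at least $\frac13$. So the variance of $\Phi_k$ is bounded away from zero.

Suppose that $F$ is Bernoulli and let $\eta>0$. There is a partition $\cA'$ with the same labels as $\cA$ which differs from it on a set of measure at most $\eta$, and which depends on only finitely many consecutive coordinates, say $l$, of the independent sequence. Let $\Phi_k'(y)$ be the Hamming distance from the $\cA'$-name of $y$ to the set of $\cA$-names of points of $U_k$, all of length $n_k$. Then
$$
\int|\Phi_k-\Phi_k'|^2\,d\mu\le\int|\Phi_k-\Phi_k'|\,d\mu\le\eta .
$$
The function $\Phi'_k$ depends on at most $n_k+l$ independent variables, and it changes by at most $l/n_k$ when one of them is altered. By the Efron--Stein inequality its variance is at most $(n_k+l)\,l^2/n_k^2$, which tends to zero. Thus $\limsup_k\mathrm{Var}(\Phi_k)\le\eta$ for every $\eta>0$, a contradiction. Hence $F$ has the $K$ property and is not Bernoulli.
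\end{proof}

\end{document}
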